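# A local limit theorem for the Lorentz mirror walk in dimensions three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Random mirrors are placed on $\mathbb Z^d$ at density $p$, and a ray of light is sent from the origin. Elboim, Gloria and Hernández proved that, for $d\ge4$ and small $p$, its mean square displacement is diffusive until time $e^{\log^2(1/p)}$. We extend their theorem to all $d\ge3$ and all times. We then determine the law of the ray at the scale of a single edge: it satisfies a local limit theorem, uniformly in the edge and with a polynomial error. This gives exact asymptotics, of order $t^{-d/2}$ and $|x|^{2-d}$, for the probabilities of closing at time $t$ and of reaching a distant edge.

## 1. Introduction and main result

### 1.1. Transport among random mirrors

A ray moving among random mirrors either closes into a loop or escapes to infinity. For $d\ge3$ and a small density of mirrors, one expects most rays to escape and to resemble random walks at large scales. The prediction extends to rare events. Physical arguments and simulations for loop models [NCSOS] indicate that long finite loops are Brownian, so that an edge lies on a loop of length $t$ with probability of order $t^{-d/2}$.

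The obstacle is memory. The argument of Kesten and Papanicolaou [KP] identifies the ray with a Markov walk only until it first interacts with its past. At a fixed density such interactions occur at all scales. We show that their effect on the leading order of the transition probabilities is to change the diffusion constant and to add a factor attached to the two ends of the path.

### 1.2. The local limit theorem

Let $\mathbf M_d$ be the set of maps $m$ of $\{\pm e_j\}_{j\le d}$ to itself with $m(-m(v))=-v$ and $m(v)\ne-v$. Independently, each site $x$ is empty with probability $1-p$, in which case $\omega_x$ acts as the identity. Otherwise it carries a mirror $\omega_x$, uniform in $\mathbf M_d$. A *state* $z=(x,v)$ is a directed edge, and the dynamics is the permutation
$$U(x,v)=(x+v,\omega_{x+v}(v)).$$
The mirror walk is $W(t)=(X(t),V(t))=U^tz_0$, where $z_0=(0,e_1)$. Let $\tau\le\infty$ be its period and $\theta=\mathbb P(\tau=\infty)$.

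**Theorem 1.1.** *Let $d\ge3$ and $0<p\le p_0(d)$. For every $T\ge p^{-5/4}$,*
$$\Big|\frac pT\,\mathbb E|X(T)|^2-\frac{2d-1}{d-1}\Big|\le p^{1/8}.$$
*Moreover $\theta\ge1-p^{3/4}$, and $\sigma^2=\lim_{T\to\infty}\mathbb E|X(T)|^2/(d\theta T)$ exists.*

Let $\mathsf g_t(x)=(2\pi\sigma^2t)^{-d/2}e^{-|x|^2/(2\sigma^2t)}$. Let $\vartheta(z)$ be the probability that the states $U^sz_0$, $s\ge0$, and $U^{-s}z$, $s\ge1$, all lie on different undirected edges. Our main result is the following.

**Theorem 1.2.** *Let $d\ge3$ and $0<p\le p_0(d)$. There are $c(d)>0$ and $C(d,p)$ such that, for all $t\ge1$ and all $z=(x,v)$ with $x_1+\dots+x_d\equiv t\pmod 2$,*
$$\Big|\mathbb P\big(W(t)=z,\ \tau\ge t\big)-\frac{\vartheta(z)}{d\,\theta}\,\mathsf g_t(x)\Big|\le Ct^{-d/2-c}.$$
*Furthermore $\vartheta(z_0)=\theta$, and $\vartheta(z)=\theta^2+O(|x|^{-1/3})$ as $|x|\to\infty$.*

**Corollary 1.3.** *As $t\to\infty$ through even integers, and as $|x|\to\infty$,*
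$$\mathbb P(\tau=t)=\frac{1+O(t^{-c})}{d\,(2\pi\sigma^2t)^{d/2}},\qquad 
\mathbb P\big(W\text{ visits }(x,v)\big)=\frac{\theta\,\Gamma(\frac d2-1)}{4d\,\pi^{d/2}\sigma^2}\cdot\frac{1+O(|x|^{-c})}{|x|^{d-2}}.$$

The closest earlier work is by Elboim, Gloria and Hernández [EGH]. They prove the estimate of Theorem 1.1 for $d\ge4$ and $T\le e^{\log^2(1/p)}$, with error $p^{1/9}$. Their induction builds on the work of Elboim and Sly [ES] on the interchange process in $d\ge5$, and on a coupling of Lutsko and Tóth [LuT]. From these papers we take the plan of propagating diffusive bounds by concatenation. Klippel [K] recently obtained infinite cycles for the interchange process in all $d\ge3$, by a different method. A hierarchical mirror model is treated in [LeT].

We do not remove the assumption that $p$ is small. Nor is the exponent $1/8$ expected to be sharp: the true error should be of order $p+(pT)^{-1}$.

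### 1.3. Ideas in the proof

In [EGH, ES] the walk is shown to avoid its past. In dimension three it does not, and we use instead that $U$ is unitary and reversible. We compare the ray with a *noisy walk*, a Markov chain in the fixed environment which resamples the site it meets about once every $T$ steps.

The first idea is that a function which varies slowly along rays has almost no oscillation at scales where diffusion is already known. This resembles the multiscale Poincaré inequality of [AKM]. Applied to the indicator of one ray, it shows that self-interactions are sparse. Applied to general functions, it gives a Poincaré inequality for the noisy walk.

The second idea is that resampling a site which is visited only once does not change the annealed law. Hence Nash's heat kernel bound [N] passes from the noisy walk to the ray with a small loss. The comparison is path by path, so it applies to events of probability $t^{-d/2}$.

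Finally, the Efron–Stein inequality, used as in quantitative homogenization [GO], shows that the noisy walk is self-averaging when $d\ge3$. This yields concatenation, and diffusion at the next scale.

### 1.4. Organization of the paper

Section 2 defines the auxiliary walks, and Section 3 states the induction hypotheses. Sections 4–8 carry out the induction and prove Theorem 1.1. Section 9 proves Theorem 1.2.

We fix exponents $1\gg a\gg b\gg\epsilon>0$, in this order and depending only on $d$, and then take $p$ small. Before Section 9, the constants $C,c$ depend only on $d$. At a time scale $t\ge1/p$, we write $A\prec B$ for $A\le t^{C\epsilon}B$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-c\log^2t}$. Polynomial union bounds are left implicit.

Distances are in the sup norm. An *$r$-cube* is a cube of the grid of mesh $r$. Where needed, side lengths are rounded to powers of two and auxiliary times to even integers. We set
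$$L_t=\sqrt{t/p},\qquad \eta=1/\log(1/p),\qquad r_0\asymp\eta/p,\qquad t_*\asymp\eta^{-9}/p .$$

## 2. Driving process and noisy walk

### 2.1. Preliminary estimates

The *ray* from $z$ is $(U^sz)_{s\ge0}$. The reversal $\mathsf r(x,v)=(x+v,-v)$ satisfies $\mathsf rU\mathsf r=U^{-1}$. So does the involution $\mathsf R=U\mathsf r$, which fixes the site. No orbit contains both $z$ and $\mathsf rz$, since it would backtrack halfway between them. A *trail* is a stretch of distinct consecutive states of an orbit, so it uses each edge at most once. Since $U$ is a translation-covariant permutation, the environment seen from a ray with uniform initial direction is stationary.

We identify a set of sites with the set of states above it. We write $Uf=f\circ U$, and $\|f\|_A$, $\|f\|_{1,A}$ for the $\ell^2(A)$ and $\ell^1(A)$ norms.

The *weight* $w(x)$ is $1$ at a mirror and $p$ at an empty site. The weight of a path is the sum of $w$ over its visits. Newly visited sites are mirrors independently with probability $p$. Therefore, outside an event of probability $2e^{-cps}$,
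$$s\text{ steps of a given ray meet at most }2ps\text{ mirrors, and at least }cps\text{ if they form a trail.}\tag{2.1}$$
Such a trail has weight at most $Cps$.

Let $Z$ be a function of independent variables, and let $Z^{(i)}$ be obtained by resampling the $i$-th one. By [BBLM, Theorem 2] and Jensen's inequality,
$$\|Z-\mathbb EZ\|_{L^q}\le C\sqrt q\,\Big\|\Big(\sum_i|Z-Z^{(i)}|^2\Big)^{1/2}\Big\|_{L^q},\qquad q\ge2.\tag{2.2}$$
We use this for polynomially bounded $Z$ and $q\le\log^{3/2}t$, so events of probability $e^{-c\log^4t}$ can be ignored on the right. For $q=\log^{3/2}t$, a deviation of $t^\epsilon$ times the bound has probability at most $e^{-\epsilon\log^{5/2}t}$.

### 2.2. The two Markov walks

The *driving walk* $\tilde X$ sees an independent copy of $\omega_0$ at every step. Its properties are collected in Appendix A.

For even $T\ge p^{-6/5}$, set
$$L=L_T,\qquad\rho=\frac1{pT},\qquad\delta=\min\big(p^{0.78},T^{-1/(40d)}\big),\qquad h=\lfloor T^{1/(10d)}\rfloor\,1_{T\ge p^{-4}}.$$
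Then $\rho^2h^d\le\delta/T$. Let $O=O_T$ be the set of states of period larger than $L_T$, and $\theta_T=\mathbb P(z_0\in O_T)$. We use these two notations for all $T\ge1/p$. Let $\mathcal V_s$ be the set of sites $x$ such that no ray from $x$ returns to $x$ within $s$ steps. This property does not depend on $\omega_x$. Put $\mathcal V=\mathcal V_h$.

On arriving at a site $y$, the *noisy walk* tosses a coin with success probability $\rho$ and draws an independent copy $\tilde\omega$ of $\omega_y$. The time is *active* if the coin succeeds, $y\in\mathcal V$ and $\tilde\omega\ne\omega_y$. This has probability at most $\rho w(y)$. The walk uses $\tilde\omega$ at active times and $\omega_y$ otherwise. Its transition matrix $P_0$ is doubly stochastic.

We kill the walk outside $O$. Thus its transition matrix becomes $P=1_OP_01_O$, with $P^0=1_O$, and $P^*=\mathsf rP\mathsf r$.

### 2.3. Coupling with the mirror walk

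Attach a coin $\xi_x$ and a copy $\tilde\omega_x$ to every site. A site whose coin succeeds is a *mark*, and a mark is *crowded* if another mark lies within distance $h$. Let $\omega'_x=\tilde\omega_x$ at the uncrowded marks of $\mathcal V(\omega)$, and $\omega'_x=\omega_x$ elsewhere.

Run one noisy walk in $\omega$, or two in succession, for at most $t$ steps each. Use $(\xi_x,\tilde\omega_x)$ at the first arrival at $x$, and fresh variables at later arrivals. A *defect* is a pair of times spent at the same site, at least one of them active, or a pair of active times at sites within distance $h$.

**Lemma 2.1.**

*(a) The triples $(\omega,\omega',\xi)$ and $(\omega',\omega,\xi)$ have the same law.*

*(b) A surviving walk with no defect and no active time at a crowded mark follows the ray of $\omega'$. Given $\omega$, the walk visits a crowded mark with probability at most $C\delta t/T$.*

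*(c) In $\omega'$, let $M$ be the total weight of the visits of the rays to those sites of $\mathcal V(\omega')$ that they visit more than once. Given $\omega'$, the following holds outside an event of probability $C\rho M+C\delta t/T$. The rays visit no site with $\omega_x\ne\omega'_x$ twice, and the walks follow them without defect until the first killing.*

*Proof.* Whether an uncrowded mark lies in $\mathcal V$ depends only on unmarked sites, which gives (a).

The first claim of (b) follows by induction on time. For the second, consider two sites within distance $h$. The walk uses neither of their coins before it visits one of them. Summing over pairs gives $C\rho^2h^dt$.

For (c), exclude the following events along the rays of $\omega'$:

- a crowded mark is visited;
- a site visited twice has $\omega_x\ne\omega'_x$;
- at a repeated visit to some $x\in\mathcal V(\omega)$, the coin succeeds and the copy differs from $\omega'_x$.

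A site of $\mathcal V(\omega)\setminus\mathcal V(\omega')$ has a mark within distance $h$. So by (a), these events have total probability at most $C\rho M+C\rho^2h^dt$. Outside them, induction on time gives the claim. ∎

## 3. Induction hypotheses and structure of the proof

Let $\Pi_r$ be the orthogonal projection onto functions constant on every $r$-cube. In particular $\Pi_1$ averages over directions. Put $Q_s=s^{-1}\sum_{j<s}U^j$ and $T_r=pr^{2+10b}$.

**Assumption (H1): Dispersion at scale $r$.** Each $2r$-cube can be declared good or bad from the environment within distance $r^3$, and is bad with probability at most $e^{-\log^2r}$. Every $\phi$ in the range of $\Pi_r-\Pi_{2r}$ that is supported on good cubes satisfies
$$\|1_{O_{T_r}}Q_{T_r}\phi\|\le r^{-b}\|\phi\|.$$

**Assumption (H2): Transport at time $T$.** Let $L_TT^{-7b}\le r\le L_T$. Fix a parity and two $r$-cubes $B,B'$ within distance $4L_T$. With probability at least $1-e^{-\log^2T}$, the map $U^T$ sends at least $c_0r^{2d}L_T^{-d}$ states of $O_T\cap B$ of that parity into $B'$.

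The constant $c_0(d)>0$ is fixed in Section 8.3. We write $\mathcal H(\bar T)$ if (H1) holds for all dyadic $r\ge r_0$ with $T_r\le\bar T$, and (H2) holds for all even $T\in[p^{-6/5},\bar T]$.

**Theorem 3.1.** *$\mathcal H(\bar T)$ holds for every $\bar T$.*

The statement $\mathcal H(1/p)$ is vacuous. In Sections 5–8 we assume $\mathcal H(\bar T)$ for some $\bar T\ge1/p$ and prove $\mathcal H(2\bar T)$. Section 5 combines (H1) with the short-time estimates of Section 4 to control self-interactions and displacements. Section 6 adds (H2) to obtain mixing of the noisy walk. Section 7 deduces concatenation, and Section 8 recovers both hypotheses.

## 4. The Kesten–Papanicolaou argument

**Lemma 4.1.** *The mirror walk and the driving walk can be coupled to agree up to time $t$ with probability at least $1-Cp^2t$.*

*Proof.* Give each site the value drawn at the first arrival of the driving walk. The walks agree unless the driving walk draws a mirror at a site that it also visits at another time. By Lemma A.1(b) and time reversal, this has probability at most $Cp^2$ at each step. ∎

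We need a version for many trails at once. A *piece* is a trail of length $t_*$. For a family $\Gamma$ of trails, let $w_2(\Gamma)$ be the total weight of the sites visited more than once.

**Proposition 4.2.** *Fix a cube of side $3t_*$. W.o.p. at scale $1/p$, every piece in it has weight at most $Cpt_*$, and every family $\Gamma$ of $k\le p^{1-d+b/4}$ edge-disjoint pieces in it satisfies $w_2(\Gamma)\le C\eta kpt_*$.*

*Proof.* The first claim is (2.1). Below, lines and planes are axis-parallel and restricted to the cube.

*Step 1. Counting repeated visits.* Explore the pieces in turn. Call *nodes* the starting sites and the mirrors found. A step is *aligned* if some line through the site it reaches, perpendicular to the step, contains another node found earlier. Let $\Xi$ be the number of aligned steps, and $\Xi'$ the number of them that discover a mirror.

Alignment is known before the site is revealed, so $\exp(\Xi'-2p\Xi)$ is a supermartingale. A union bound over the starting states shows that, w.o.p., $\Xi'\le2p\Xi+k\eta^{-2}$ for all families.

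A repeated visit to a site that is not a node is aligned. To treat the nodes, consider the bipartite graph joining each node to the $d$ lines through it. A new mirror is reached along a line that already contains a node, so it raises the cycle rank only if the step is aligned. Hence the cycle rank is at most $d(\Xi'+k)$.

The segments of $\Gamma$ between consecutive nodes form a second graph. It is a forest on each line, so its cycle rank is no larger. Its number of edges is the number of visits to nodes minus $k$. There are therefore at most $C(\Xi'+k)$ repeated visits to nodes, and
$$w_2(\Gamma)\le C(p\Xi+k\eta^{-2}).\tag{4.1}$$

A node accounts for at most one aligned step in each straight run. So a single piece has $\Xi\le C(pt_*)^2$. It has at most $C\eta^{-2}$ repeated visits to mirrors, and at most $1/p$ repeated visits in all.

*Step 2. Few pieces stay in few planes.* We claim the following, w.o.p. For every union $A$ of $j$ planes, $1\le j\le p^{2-d+b/8}$, fewer than $jp^{-1/2}$ edge-disjoint pieces spend more than $\eta t_*$ steps in $A$.

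By Step 1, such a piece contains a *witness*: a subtrail that meets no mirror twice and ends at its $\lceil\eta^{-5}/p\rceil$-th visit to $A$. We record a witness together with the positions of its mirrors.

By Lemma A.1(a), the expected number of visits of the driving walk to $A$ in $t_*$ steps is at most $\eta^{-2}/p+Cjt_*^3p^d\le2\eta^{-2}/p$. By the Markov property, the possible witnesses from a given state have total probability at most $e^{-c\eta^{-3}}$ for the driving walk.

Suppose there are $jp^{-1/2}$ edge-disjoint witnesses. Keep each with probability $c/(pt_*)$, and discard those that share sites of total weight at least $1$ with other kept witnesses. On average at least half of those kept remain. So there are $j$ witnesses with no common mirror and at most $Cj/p$ repeated visits.

The probability that $j$ such prescribed witnesses occur is at most $(1-p)^{-Cj/p}\le C^j$ times the product of their driving-walk probabilities. Summing over $A$ and the witnesses gives $(Ct_*^{2d}e^{-c\eta^{-3}})^j$, which proves the claim.

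*Step 3. Conclusion.* Call a plane *heavy* if it contains at least $\eta/p$ nodes. The number of heavy planes is $j\le Ckp\eta^{-10}$. By Step 2, the family spends at most $\eta kt_*+jp^{-1/2}t_*\le2\eta kt_*$ steps in them. Each of its at most $Ckpt_*$ straight runs has at most $d\eta/p$ other aligned steps. Hence $\Xi\le C\eta kt_*$, and (4.1) concludes. ∎

## 5. Self-interactions and traveling far

### 5.1. Functions that vary slowly along rays

**Lemma 5.1.** *Let $r\ge r_0$. Suppose that cubes of a grid of mesh at most $2r$ are bad with probability at most $e^{-c\log^2r}$, depending on the environment within distance $r^3$. For $s\ge1/p$, w.o.p. every trail of length $s$ from the origin spends at most $r^{-2}s$ steps in bad cubes.*

*Proof.* If $r\ge s^{1/(20d)}$, then w.o.p. no bad cube is within reach. Otherwise, a violating trail visits $j=\lceil sr^{-3d-3}\rceil\ge\sqrt s$ sites of bad cubes at mutual distances greater than $3r^3$. Their successive differences have total length at most $s$, so there are at most $(Cs/j)^{dj}\le r^{Cj}$ choices. By independence, the probability is at most $(r^Ce^{-c\log^2r})^j\le e^{-j}$. ∎

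**Lemma 5.2.** *Let $1/p\le s\le S\le s^2$, and let $R\ge r_0$ satisfy $T_R\le\min(\bar T,p^bS)$. W.o.p.,*
$$\|(\Pi_{r_0}-\Pi_R)Q_Sf\|\le p^{b/2}\|f\|$$
*for every $f$ supported on states of $O_{T_R}$ of period at least $s$ within distance $s^{10}$ of the origin.*

*Proof.* Put $g=Q_Sf$, and let $r\in[r_0,R)$ be dyadic. By Jensen's inequality and Lemma 5.1, the norm of $g$ on the bad $2r$-cubes is at most $2r^{-1}\|f\|$. Let $\phi$ be the restriction of $(\Pi_r-\Pi_{2r})g$ to the good ones. By (H1),
$$\|\phi\|^2=\langle g,Q_{T_r}\phi\rangle+\langle g-Q_{T_r}^*g,\phi\rangle\le(r^{-b}+2T_r/S)\|f\|\|\phi\|.$$
Now sum over $r$. ∎

### 5.2. Self-interactions are sparse

**Proposition 5.3.** *Let $\eta^{-11}/p\le s\le\bar T^{1.1}$. W.o.p., if the first $s$ steps of $W$ form a trail $\gamma$, then $w_2(\gamma)\le C\eta ps$.*

*Proof.* Let $f=1_\gamma$. We first show that $\|\Pi_{r_0}f\|^2\le Cp^bs$. For $s\le p^{-5/2}$, use $\|\Pi_{r_0}f\|^2\le s^2r_0^{-d}$. For larger $s$, apply Lemma 5.2 with $R\asymp s^{2/5}$ and $S=s^{0.95}$, together with
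$$\|f-Q_Sf\|^2\le2S,\qquad \|\Pi_RQ_Sf\|^2\le s^2R^{-d}.$$

Cut $\gamma$ into pieces. The remainder has weight at most $C\eta ps$ by (2.1). Let $k_B$ be the number of pieces meeting the $t_*$-cube $B$. Then
$$\sum_B(k_Bt_*)^2\le Ct_*^d\|\Pi_{t_*}f\|^2\le Ct_*^dp^bs.$$
So the cubes with $k_B>p^{1-d+b/4}$ satisfy $\sum k_Bt_*\le\eta s$.

By Lemma 5.1, the trail spends at most $p^2s$ steps in cubes $B$ for which Proposition 4.2 fails in $3B$. In the other cubes, use its first bound if $k_B>p^{1-d+b/4}$, and its second bound otherwise. Since $\sum_Bk_B\le Cs/t_*$, the result follows. ∎

**Lemma 5.4.** *Let $p^{-6/5}\le T\le\bar T$. W.o.p., if $z_0\in O$, then $W$ spends at most $C\eta L$ of its first $L/2$ steps outside $\mathcal V$.*

*Proof.* We may assume $h>0$. Flag each site independently with probability $\kappa=\eta/h$, and reveal sites and flags along the ray. When the ray reaches an unrevealed flagged site $x$, first follow the $2d$ rays from $x$ for $h$ steps or until they return. Only then reveal $\omega_x$. All Chernoff bounds below have exponent at least $c\eta\kappa pL\ge T^c$.

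The side rays reveal at most $C\eta L$ sites, of which at most $C\eta\kappa L$ are flagged. Suppose the ray visits $N\ge C'\eta L$ sites outside $\mathcal V$, with $C'$ large. Then at least $\kappa N/4$ of them are flagged and unrevealed when reached.

At such a site, a returning ray and its reversal give two returning directions, and at least one is available to the walk. So, with conditional probability at least $p/(2d)$, the site is a mirror that the walk revisits within $h$ steps. This produces at least $cp\kappa N$ flagged mirrors visited twice. By Proposition 5.3 and the independence of the flags, there are at most $C\eta\kappa pL$ of these. Hence $N\le C\eta L$. ∎

### 5.3. Large displacements

**Proposition 5.5.** *For $1/p\le t\le3\bar T$,*
$$\mathbb P\Big(\max_{s\le t}|X(s)|>t^\epsilon L_t\Big)\le e^{-\log^4t}.$$

*Proof.* We may assume $pt\ge\eta^{-13}$. Start at a mirror in a uniform direction, and let $Z_j$ be the position at the $j$-th visit to a mirror. Fix a large $q=q(d,\epsilon)$ and put $m(n)=\|\max_{j\le n}|Z_j|\|_{L^q}$. By stationarity, $m$ is subadditive, and $m(1)\le C_q/p$. With $K=\lfloor1/\eta\rfloor$, we claim that
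$$m(Kn)\le C_q\sqrt K\,m(n)\qquad\text{for }\eta^{-12}\le n\le Cpt.\tag{5.1}$$

Consider the walk which, at each visit to a mirror, makes with probability $1/n$ a uniform non-backtracking choice instead of obeying the mirror. Let $y_i$ be the state leaving the $i$-th such choice. Let $\bar y_i$ be the state at the next choice that points back along the path, and $D_i$ the displacement between them.

The kernels $y_i\mapsto\bar y_i$ and $\bar y_{i-1}\mapsto y_i$ are symmetric. So the sequence, seen from the walk, is stationary and invariant under reversal. By subadditivity, the diameter of a segment between choices has $L^q$ norm at most $C_qm(n)$.

We use forward and backward martingales, as in [LZ, NPSS]. Let $\mu(y)$ be the mean of $D_i$ given $\omega$ and $y_i=y$. Let $B_i$ be the sum of $\mu$ over the states at the site of $y_i$. Then
$$D_i-\mu(y_i)\qquad\text{and}\qquad\mu(y_i)-\frac{B_i-\mu(\bar y_{i-1})}{2d-1}$$
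are forward martingale differences, while
$$-D_{i-1}-\mu(\bar y_{i-1})\qquad\text{and}\qquad\mu(\bar y_{i-1})-\frac{B_i-\mu(y_i)}{2d-1}$$
are backward ones. The second minus the fourth equals $\frac{2d-2}{2d-1}(\mu(y_i)-\mu(\bar y_{i-1}))$. Hence $D_{i-1}+D_i$ is a fixed linear combination of the four. By Burkholder's inequality, the maximal displacement during $2K+1$ segments has $L^q$ norm at most $C_q\sqrt K\,m(n)$.

Now stop the mirror walk at the first $j\le Kn$ with $|Z_j|\ge u$. The stopped path is a trail. By (2.1) and Proposition 5.3, w.o.p. at most $Cn$ of its mirror visits are at mirrors visited twice. A uniform choice at a mirror visited once does not change the annealed probability of the path. So the auxiliary walk follows this path, making at most $2K$ choices, with at least $\frac12(1-1/n)^{Cn}\ge c$ times its true probability. Integrating over $u$ gives (5.1). The exceptional event is negligible by Cauchy–Schwarz.

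Since $C_q\le K^{\epsilon/4}$ for small $p$, iteration gives $m(n)\le C_q\eta^{-13}n^{1/2+\epsilon/4}/p$. Apply Markov's inequality from the first mirror that a ray meets, and use (2.1). With probability at least $1-t^{-9d}$, no ray from a given site moves farther than $t^{\epsilon/2}L_t$ in $t$ steps.

This event depends only on the environment within that distance. A ray that moves farther than $t^\epsilon L_t$ visits $j=\lceil\log^4t\rceil$ sites at which these events fail and are independent. The probability of this is at most $(Ct^d\cdot t^{-9d})^j$. ∎

## 6. Mixing of the noisy walk

Fix an even $T\in[p^{-6/5},\bar T]$, and put $\lambda\asymp LT^{2\epsilon}$. We write $A^+$ for the $C\lambda$-neighbourhood of $A$, where $C$ may grow from line to line.

Call $\omega$ *regular* if the bounds of (2.1) and Proposition 5.5 hold for all times between $L/2$ and $3T$, and for all rays starting within distance $T^3$ of the origin. This fails with probability at most $e^{-c\log^4T}$.

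In a regular environment, $T$ steps along an orbit of $O$ have weight at most $C/\rho$. So the noisy walk has no active time in its next $T$ steps with probability at least $c$. Consequently it moves at most $\lambda$ in $2T\log^2T$ steps, except with probability $e^{-c\log^2T}$.

### 6.1. A Poincaré inequality

Define the dissipation
$$\mathfrak df(z)=\sum_{z'}P_0(z,z')|f(z')-f(Uz)|^2,\qquad\mathcal D_A(f)=\sum_{s<T}\sum_{z\in A}\mathfrak d(P^sf)(z).$$
The variance of $f$ under $P_0(z,\cdot)$ is at least $\frac12\mathfrak df(z)$. Hence the total dissipation satisfies
$$\mathcal D(f)\le2\big(\|f\|^2-\|P^Tf\|^2\big).\tag{6.1}$$

Let $\mathbf 1$ be the indicator of the states of $O$ of one parity. For $f$ supported on these states, put $\operatorname{osc}_A(f)=\min_c\|f-c\mathbf 1\|_A^2$. Let $\bar L\in[L,2L)$ be a power of two, and $\Lambda_i=\bar Li+[0,2\bar L)^d$ for $i\in\mathbb Z^d$.

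**Proposition 6.1.** *W.o.p., for every such $f$ and every set $A$ within distance $T^2$ of the origin,*
$$\sum_{i:\Lambda_i\cap A\ne\emptyset}\operatorname{osc}_{\Lambda_i}(f)\le C\mathcal D_{A^+}(f)+C\zeta\|f\|_{A^+}^2\tag{6.2}$$
*with $\zeta=\eta$. This remains true if $h$ is replaced by $0$. One may take $\zeta=\delta$ if each $\Lambda_i$ meeting $A^+$ contains at most $C\delta L^d$ sites of $\mathcal V\setminus\mathcal V_L$.*

*Proof.* Let $S=T^{1-b}$, and let $R$ be the largest power of two with $T_R\le T^{1-2b}$. Then $LT^{-7b}\le R\le L$ and $R\ge r_0$. Assume that $\omega$ is regular, and that the conclusions of Lemma 5.2, Lemma 5.4 and (H2) for $R$-cubes hold throughout the region considered. By (H2), $\mathbf 1$ has density at least $c$ in every $R$-cube.

The rest of the proof is deterministic and uses properties of $\omega$ only in $A^+$.

*Step 1. The free evolution.* Put $\nabla f(x)=1_{\mathcal V}(x)\max_{v,v'}|f(x,v)-f(x,v')|$. At a site of $\mathcal V$, every non-backtracking direction has probability at least $c/T$. So $\|\nabla f\|_A^2\le CT\sum_{A^+}\mathfrak df$.

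Also $|(P-U)f(z)|^2\le\rho w(Uz)\mathfrak df(z)$. Insert this into $P^t-U^t=\sum_{s<t}U^{t-1-s}(P-U)P^s$ and apply Cauchy–Schwarz along the orbit. This gives $\|P^tf-U^tf\|_A^2\le C\mathcal D_{A^+}(f)$ for $t\le T$. Therefore
$$\frac1T\sum_{t<T}\|\nabla U^tf\|_A^2\le C\mathcal D_{A^+}(f).\tag{6.3}$$

*Step 2. Near invariance.* Let $z\in O$ and $0\le u\le T/2$. By Lemma 5.4, for at least half of the times $t<T/2$, the sites of both $U^{-t}z$ and $U^{u-t}z$ lie in $\mathcal V$. For such $t$, compare each of these two states with its image under $\mathsf R$:
$$|f(z)-f(U^{2t}\mathsf Rz)|\le(\nabla U^tf)(U^{-t}z),$$
$$|f(U^{2u}z)-f(U^{2t}\mathsf Rz)|\le(\nabla U^{t+u}f)(U^{u-t}z).$$
Averaging over $t$ and using (6.3) gives $\|f-U^{2u}f\|_A^2\le C\mathcal D_{A^+}(f)$.

Put $g=Q_Sf$ and
$$E_f=|f-U^Tf|^2+|f-2\cdot\mathbf 1g|^2+(\nabla g)^2.$$
Then $\sum_AE_f\le C\mathcal D_{A^+}(f)$. For the second term, note that $2\cdot\mathbf 1g$ is an average of functions $U^{2u}f$. For the third, compare each $U^sf$, $s<S$, with $U^{s+2u}f$, average over $u<T/4$, and use (6.3).

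*Step 3. One cube.* Let $\Lambda=\Lambda_i$ and $N=\|f\|_{2\Lambda}$, where $2\Lambda$ is the concentric double. A ray moves less than $L$ in $2S$ steps. Hence $\|g-U^sg\|_\Lambda\le2sN/S$ for $|s|\le S$. By Jensen's inequality, $\|1_Gg\|_\Lambda^2\le C\eta N^2$ whenever the set $G$ occupies a fraction at most $C\eta$ of every stretch of length $S$ in $O$.

Taking $G=\mathcal V^c$ gives
$$\|g-\Pi_1g\|_\Lambda^2\le C\sum_\Lambda E_f+C\eta N^2.$$

The variance of $\Pi_1g$ on an $r_0$-cube is at most the sum over $j$ of its mean variances along the lines parallel to $e_j$. On each such line, replace $\Pi_1g$ by $g(\cdot,e_j)$, at the cost just estimated. If the line has no mirror in the cube, these states are consecutive on an orbit, and we use the bound on $g-U^sg$. The remaining states are within $r_0$ steps of a mirror. They form an admissible set $G$, since $pr_0\asymp\eta$.

So the last display also holds with $\Pi_{r_0}$ in place of $\Pi_1$. By Lemma 5.2, applied to $f1_{2\Lambda}$, it holds with $\Pi_R$. Thus $F=2\Pi_Rg$ satisfies $\|f-F\mathbf 1\|_\Lambda^2\le C\sum_\Lambda E_f+C\eta N^2$.

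Finally, (H2) gives
$$c_0\frac{R^{2d}}{L^d}\sum_{B,B'\subset\Lambda}|F_B-F_{B'}|^2\le\sum_{z:\ z,\,U^Tz\in\Lambda}\mathbf 1(z)\,|F(z)-F(U^Tz)|^2,$$
where $B,B'$ run over $R$-cubes. Replacing $F$ by $f$ on the right, we obtain
$$\operatorname{osc}_\Lambda(f)\le C\sum_\Lambda E_f+C\eta\|f\|_{2\Lambda}^2.\tag{6.4}$$
Summing over $i$ proves (6.2) with $\zeta=\eta$.

*Step 4. Absorption.* Apply (6.4) to $f-c\mathbf 1$, where $c$ is the optimal constant in $2\Lambda_i$. The function $E_{\mathbf 1}\le1$ is supported on $\mathcal V\setminus\mathcal V_L$. Since neighbouring cubes overlap, the additional assumption gives
$$\operatorname{osc}_{\Lambda_i}(f)\le C\sum_{\Lambda_i}E_f+C\delta\|f\|_{2\Lambda_i}^2+C\eta\sum_{\|j-i\|_\infty\le1}\operatorname{osc}_{\Lambda_j}(f).$$
Sum over $i$ and iterate $\log^2T$ times. ∎

Let $f$ be supported within distance $T^2$ of the origin, and let $r\ge\bar L$. The discrete Poincaré inequality for the means of $f$ on the cubes $\Lambda_i$ turns (6.2) into
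$$\sum_{r\text{-cubes }B}\operatorname{osc}_B(f)\le C(r/L)^2\big(\mathcal D(f)+\zeta\|f\|^2\big).\tag{6.5}$$
If $(r/L)^2\zeta\le c$, we obtain the Nash inequality
$$\|f\|^2\le C(r/L)^2\mathcal D(f)+Cr^{-d}\|f\|_1^2.$$
By (6.1), $\|P^{jT}1_z\|^2$ then decreases by a factor $1-c(L/r)^2$ at each step $j$ until it reaches $Cr^{-d}$. The same holds for $P^*$ by reversal. Hence, w.o.p., for $z$ within distance $T^2/2$ of the origin,
$$P^s(z,z')\le Cr^{-d}\qquad\text{for }s\ge C(r/L)^2\,T\log T.\tag{6.6}$$

### 6.2. Anticoncentration of the mirror walk

**Lemma 6.2.** *Let $\eta^{-2}p^{-6/5}\le t\le3\bar T$, and let $0\le t_1<t_2\le t$ with $t_2-t_1\ge t/4$. Let $H\in[0,t^2]$ be a function of the two arms $(U^sz_0)_{0\le s\le t_1}$ and $(U^{-s}z)_{0\le s\le t-t_2}$. Then*
$$\mathbb E[H;\,W(t)=z,\ \tau\ge t]\le t^\epsilon L_t^{-d}\,\mathbb EH+e^{-c\log^2t}.$$

*Proof.* Use the noisy walk with $T=t/(C\log t)$ and $h=0$. At each time in $(t_1,t_2]$, toss a coin and draw a copy along the *mirror* walk, and define active times as before.

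Call the outcome *clean* if the active sites are visited only once, and the active times are more than $L$ apart from each other and from $t_1,t_2$. Suppose the trail satisfies (2.1) and Proposition 5.3. The first requirement then has conditional probability at least $e^{-C\rho\eta pt}=t^{-C\eta}$. Given the first, the second fails with probability at most $C(t/T)(L/T)\le\frac12$.

On a clean outcome, exchange the value of each active site with the copy drawn there. For a given path and set of active times, this preserves the measure. In the new environment the arms are unchanged, and the noisy walk follows the same path from time $t_1$ to time $t_2$. It is not killed, because it passes through more than $L$ distinct states between active times.

Thus the left side is at most
$$2t^{C\eta}\,\mathbb E\big[H\,P^{t_2-t_1}(U^{t_1}z_0,U^{t_2-t}z)\big]+e^{-c\log^2t}.$$
Apply (6.6) with $r=\bar L$ and $\zeta=\eta$. ∎

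Taking $H=1$ gives, in the same range of $t$,
$$\mathbb P(W(t)=z,\ \tau\ge t)\le2t^\epsilon L_t^{-d}.\tag{6.7}$$
Let $\tau_0\le\tau$ be the first return time to the origin. Lemmas 4.1 and A.1(b) give $\mathbb P(\tau_0\le\eta^{-2}p^{-6/5})\le C\eta^{-2}p^{4/5}$. Summing (6.7) over later times, and using $d\ge3$, we get for all $u\ge0$
$$\mathbb P(u<\tau_0\le3\bar T),\quad \mathbb P(u<\tau\le3\bar T)\ \le\ \min(p^{0.78},u^{-1/3}).\tag{6.8}$$
The right side is at most $\delta$ for $u=h$ and for $u=L$. In particular,
$$\mathbb E\big[w(0);\,0\in\mathcal V\setminus\mathcal V_{3\bar T}\big]\le Cp\delta.\tag{6.9}$$

**Lemma 6.3.** *Let $B$ be a cube of side between $L$ and $T^2$. W.o.p., the sites of $B\cap\mathcal V\setminus\mathcal V_L$ have total weight at most $Cp\delta|B|$, and $O$ has density $\theta_T+O(\delta)$ among the states of $B$ of either parity. Consequently (6.2), (6.5) and (6.6) hold with $\zeta=\delta$.*

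*Proof.* The means are as claimed, by (6.9). Only $C|B|$ sites matter, and resampling changes each with probability at most $2p$. A change affects only the sites and states on the rays of length $L$ through that site. By (2.1), it changes the weight by at most $CpL$, and the number of states of $O$ by at most $CL$. By (2.2), the fluctuations relative to $p|B|$ and to $|B|$ are $\prec(p/L)^{1/2}\le T^{-1/5}\delta$. ∎

## 7. Concatenation of walks

In this section $p^{-6/5}\le T\le\bar T$ and $t=nT\le2\bar T$, with $1\le n\le1/\delta$.

In Lemma 2.1, stationarity and (6.9) give $\rho\,\mathbb EM\le Cn\delta$ for a single walk. Killing requires an active time in $\mathcal V\setminus\mathcal V_L$, so it also has probability at most $Cn\delta$. If $1_O(z_0)$ differs between $\omega$ and $\omega'$, then one of them has a loop of length at most $L$ through $z_0$ and through a modified site of $\mathcal V\setminus\mathcal V_L$. This has probability at most $C\delta$. Thus, outside an event of probability $Cn\delta$,
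$$1_O(z_0)\text{ agrees in }\omega,\omega',\text{ and if it is }1\text{ the noisy walk follows the ray of }\omega'\text{ until time }t.\tag{7.1}$$

**Lemma 7.1.** *Let $\phi,\psi$ be deterministic and bounded by $1$, with $\psi$ supported in a cube of side $\prec L_t$. For $s\le t$ and $2\le q\le\log^{3/2}t$, the variable $Z=\langle\phi,P^s\psi\rangle$ satisfies*
$$\|Z-\mathbb EZ\|_{L^q}\prec n^{1/2-d/4}L_t^d.$$

*Proof.* We may assume that $\psi$ has one parity and is centred at the origin. We apply (2.2), with the environments in the $\lambda$-cubes as variables. Primes denote objects after resampling one such cube $\Lambda$. We may assume that all these environments are regular, and we omit errors $e^{-c\log^2T}$.

Call $\Lambda$ *good* if, both before and after resampling, the environment agrees on $\Lambda^+$ with one in which the events of Proposition 6.1 and Lemma 6.3, centred at $\Lambda$, hold. This is a finite-range condition that holds w.o.p. So at most $\log^4T$ of the relevant cubes are not good, except with probability $e^{-c\log^4T}$.

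Write $s=JT+s'$ with $s'<T$. Put $K=P^T$, $u_j=K^jP^{s'}\psi$ and $\ell=\mathbf 1-K\mathbf 1$. Let $c_j$ be the optimal constant for $u_j$ in $9\Lambda$, and $o_j=\|u_j-c_j\mathbf 1\|_{1,9\Lambda}$. The functions $\tilde u_j=u_j+c_j(\mathbf 1'-\mathbf 1)$ satisfy
$$\tilde u_{j+1}-K'\tilde u_j=(K-K')(u_j-c_j\mathbf 1)+(c_{j+1}-c_j)(\mathbf 1'-\mathbf 1)+c_j(\ell'-\ell).$$
The matrix $K-K'$ has entries only in $7\Lambda\times7\Lambda$.

Let $\Lambda$ be good. By Lemma 6.3 and double stochasticity, $\ell$ and $\ell'$ have mass at most $CT\rho p\delta\lambda^d=C\delta\lambda^d$ in $7\Lambda$. To bound $c_{j+1}-c_j$, sum over $3\Lambda$ the identity
$$(c_{j+1}-c_j)\mathbf 1=K(u_j-c_j\mathbf 1)-(u_{j+1}-c_{j+1}\mathbf 1)-c_j\ell.$$
Since $K'$ contracts $\ell^1$, we obtain
$$|Z-Z'|\le C\sum_{j\le J}\big(o_j+\delta\|u_j\|_{1,9\Lambda}\big)+C\big(\|\psi\|_{1,9\Lambda}+\|u_0\|_{1,9\Lambda}+\|u_J\|_{1,9\Lambda}\big).$$
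By Cauchy–Schwarz, (6.2) and (6.1),
$$\sum_{\Lambda\text{ good}}|Z-Z'|^2\prec nL^d\sum_{j\le J}\big(\mathcal D(u_j)+\delta\|u_j\|^2\big)+L^d\|\psi\|^2\prec nL^d\|\psi\|^2\prec n^{1-d/2}L_t^{2d}.$$
Every other cube has $|Z-Z'|\le Cn\lambda^d$. Together these contribute $\prec n^{2-d}L_t^{2d}$. ∎

Fix $k\in\mathbb R^d$, and consider the quenched characteristic function
$$\chi_s(z)=\sum_{z'}P^s(z,z')e^{ik\cdot(x'-x)},\qquad z=(x,v),\ z'=(x',v').$$
It is a stationary field. For such fields put $\|u\|_*^2=\frac1{2d}\sum_v\mathbb E|u(0,v)|^2$. The operator $P_k=e^{-ik\cdot x}Pe^{ik\cdot x}$ contracts this norm, and $\chi_s=P_k^s1_O$. Let $m_s1_O$ be the orthogonal projection of $\chi_s$ onto $1_O$, and $\Delta_s=\|\chi_s-m_s1_O\|_*$.

**Lemma 7.2.** *For $t/4\le s\le t$, we have $\Delta_s^2\prec n^{-1/5}+n\delta$.*

*Proof.* Tile a cube $A$ of side $\asymp t^\epsilon L_t$ by $r$-cubes $B$, where $r\asymp L_tn^{-1/10}$. Let $\psi=e^{ik\cdot x}1_{CA}$, and treat the two parities separately. By (7.1) and Proposition 5.5, $P^s\psi=e^{ik\cdot x}\chi_s$ on $A$, up to a mean square error $Cn\delta$.

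By (6.5) and (6.1), the average over $s\le t$ of $|A|^{-1}\sum_B\operatorname{osc}_B(P^s\psi)$ is at most $C(r/L_t)^2$.

Apply Lemma 7.1 to $\phi=\sum_B\pm1_B$ and average over the signs. This gives
$$\sum_B\operatorname{Var}\langle1_B,P^s\psi\rangle\prec n^{1-d/2}L_t^{2d}.$$
By Lemma 6.3, the optimal constants in the cubes $B$ are therefore deterministic up to a mean square error $\prec(L_t/r)^dn^{1-d/2}+\delta$. This is at most $Cn^{-1/5}+\delta$, because $d\ge3$. By stationarity, $t^{-1}\sum_{s\le t}\Delta_s^2\prec n^{-1/5}+n\delta$.

Finally, $\Delta_s\le\Delta_u+\Delta_{s-u}$, because $P_k$ is a contraction and $|m_u|\le1$. Average this over $u\le s$. ∎

Let $\varphi_t(k)=\mathbb E[e^{ik\cdot X(t)}\mid\tau>L_t]$, for the walk with uniform initial direction. By (7.1) and (6.8),
$$|m_s-\varphi_s(k)|\le Cn\delta\qquad\text{for }T\le s\le t.\tag{7.2}$$

**Proposition 7.3.** *There is $c_1(d)>0$ such that, whenever $4/p\le t\le2\bar T$ and $t=s+s'$ with $s,s'\ge t/4$,*
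$$|\varphi_t(k)-\varphi_s(k)\varphi_{s'}(k)|\le p^{0.128}t^{-c_1}+C|k|/p.$$

*Proof.* For $t\le p^{-1.85}$, pass to the driving walk by Lemma 4.1, at a cost $Cp^{0.15}$. After time $s$, its velocity can be coupled, in mean time $C/p$, with that of an independent driving walk. This gives the term $C|k|/p$.

For larger $t$, choose $T\ge p^{-6/5}$ with $n\asymp\delta^{-5/6}$. We have $\theta_Tm_t=\langle P_k^{*s}1_O,\chi_{s'}\rangle_*$. By reversal, $P_k^{*s}1_O$ is within $\Delta_s+C|k|$ of a multiple of $1_O$. Splitting both factors orthogonally gives
$$|m_t-m_sm_{s'}|\le C(\Delta_s+|k|)\Delta_{s'}.$$
By Lemma 7.2 and (7.2), the total error is at most $t^{C\epsilon}\delta^{1/6}+C|k|$. It remains to note that $\delta^{1/6}=\min(p^{0.13},T^{-1/(240d)})$ and $T\ge\sqrt t$. ∎

## 8. Completion of the proof: induction step

### 8.1. Variance and central limit theorem

Let $\sigma_t^2=d^{-1}\mathbb E[|X(t)|^2\mid\tau>L_t]$.

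**Lemma 8.1.** *For $p^{-1.1}\le t\le2\bar T$,*
$$\Big|\frac{p\sigma_t^2}t-\frac{2d-1}{d(d-1)}\Big|\le p^{0.127}+\frac C{pt},\tag{8.1}$$
$$\big|\varphi_t(k)-e^{-\sigma_t^2|k|^2/2}\big|\le t^{-2da}\qquad\text{for }|k|\le t^a/L_t.\tag{8.2}$$

*Proof.* With uniform initial direction, the walk is centred and has scalar covariance. Integrate Proposition 7.3 against the Fourier transform of $x_1^2$, smoothly cut off at distance $2t^\epsilon L_t$. With Proposition 5.5, this gives
$$|\sigma_t^2-\sigma_s^2-\sigma_{s'}^2|\prec\big(p^{0.128}t^{-c_1}+(pt)^{-1/2}\big)L_t^2.\tag{8.3}$$
For $t\le p^{-3/2}$, Lemmas 4.1 and A.1(c) and Proposition 5.5 give (8.1) with $p^{1/5}$ in place of $p^{0.127}$. For larger $t$, halve the time repeatedly and sum (8.3).

For (8.2), halve until there are $m\asymp t^{c_2}$ nearly equal times $t_i$, where $c_2=\frac14\min(c_1,\frac1{100})$. Since $pt\ge t^{1/11}$, we get
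$$\varphi_t=\prod_i\varphi_{t_i}+O(t^{-c}),\qquad\sum_i\sigma_{t_i}^2=\sigma_t^2+O(t^{-c}L_t^2).$$
By Taylor's formula and Proposition 5.5, each factor equals $e^{-\sigma_{t_i}^2|k|^2/2}+O(t^{3a+3\epsilon}m^{-3/2})$. The total error is at most $t^{-c+Ca}$, which suffices for small $a$. ∎

Convolve with a kernel whose Fourier transform is supported in $|k|\le t^a/L_t$. Then (8.2) shows that, given $\tau>L_t$, the probability of any cube of side at most $CL_t$ is within $Ct^{-a/2}$ of its Gaussian value.

### 8.2. Concentration of the dynamics

**Proposition 8.2.** *Let $1/p\le t\le2\bar T$ and $s\le t$. Let $\phi,\psi$ be deterministic, bounded by $1$, and supported in cubes of side $CL_t$. Then $Z=\langle\phi1_{O_t},U^s\psi\rangle$ satisfies*
$$\mathbb P\big(|Z-\mathbb EZ|>t^{-a}L_t^d\big)\le e^{-\log^{9/4}t}.$$

*Proof.* Changing one site changes $Z$ by at most $Ct$. By Proposition 5.5, only $\prec L_t^d$ sites matter. If $t\le p^{-4}$, then (2.2) gives fluctuations $\prec t(pL_t^d)^{1/2}\le t^{-1/16}L_t^d$, and we are done.

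Let $t>p^{-4}$. Take $n\asymp t^{1/(200d^2)}$ and $T=t/n$, so that $n^{2d}\le\delta^{-1/2}$. We may replace $O_t$ by $O=O_T$. Indeed, the number of relevant states in $O_T\setminus O_t$ has mean at most $C\delta L_t^d$, and fluctuations $\prec L_t^{1+d/2}$ by (2.2).

We compare $Z(\omega')$ with $\langle\phi,P^s\psi\rangle$, which is concentrated by Lemma 7.1.

*Step 1. Averaging over the marks.* Resampling $(\xi_x,\tilde\omega_x)$ changes $\omega'$ at no more than $C$ sites, and only if $x$ is a mark before or after. By (2.2), applied given $\omega$,
$$\big\|Z(\omega')-\mathbb E[Z(\omega')\mid\omega]\big\|_{L^q}\prec t(\rho L_t^d)^{1/2}\le t^{-1/5}L_t^d.$$

*Step 2. The mass that is not coupled.* Given $\omega$, the value $1_O(z)$ changes with probability at most $\rho L\le t^{-1/20}$. By Lemma 2.1(b), it remains to bound the quenched probability of killing or of a defect at a single site, summed over the starting states.

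Let $T'=T\log^2T$. For $z\in O$, let $G(z)$ be the probability that, within $2T'$ steps, the walk from $z$ is killed, has a defect, or moves farther than $\lambda$. Reset $G(z)=1$ if the walk, killed at distance $\lambda$, has a $T'$-step transition probability above the bound $CL^{-d}$ of (6.6). Put $G=0$ outside $O$. Then $G(z)$ depends on the environment within distance $2\lambda$. By the estimates leading to (7.1), $\mathbb EG\prec\delta$.

Consider a defect completed between times $(j+1)T'$ and $(j+2)T'$, and let $y$ be the state at time $jT'$. If the earlier visit comes after $jT'$, the defect is counted by $G(y)$. Otherwise its conditional probability is at most $G(y)+C\rho tT'L^{-d}$, since there are at most $2\rho t$ active times apart from a negligible event. The last terms add up to $C\rho t^2L^{-d}\le t^{-1/3}$.

By double stochasticity, the required sum is thus at most $Cn\sum_{y\in A}G(y)+Ct^{-1/3}L_t^d$, where $A$ is a cube of side $Cn\lambda$.

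By Markov's inequality, a $\lambda$-cube has $\sum G>\sqrt\delta\,\lambda^d$ with probability $\prec\sqrt\delta$. These events have finite range, and $A$ contains only $Cn^d\le C\delta^{-1/4}$ such cubes. So at most $\log^4t$ of the events occur, except with probability $e^{-c\log^4t}$. In that case $n\sum_AG\prec nL^d\le n^{-1/2}L_t^d$.

Altogether, $Z(\omega')$ is within $t^{-c}L_t^d$ of a deterministic number, with the required probability. ∎

### 8.3. Proof of $\mathcal H(2\bar T)$

*Assumption (H2).* By Lemma 8.1, the expected number of states in question is at least $2c_0r^{2d}L_T^{-d}$, for some $c_0(d)>0$. Since $(r/L_T)^{2d}\ge T^{-14db}\gg T^{-a}$, Proposition 8.2 concludes.

*Assumption (H1).* Let $t=T_r\le2\bar T$, so that $L_t=r^{1+5b}$. For $r$-cubes $B,B'$, put $N_s(B,B')=\langle1_B1_{O_t},U^s1_{B'}\rangle$. Declare a $2r$-cube good if, for all $s\le t$, the rows and columns of $N_s-\mathbb EN_s$ indexed by its subcubes have $\ell^1$ norm at most $r^{d-3b}$. Propositions 8.2 and 5.5 give the required probability, since $b\ll a$.

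For $\phi$ as in (H1),
$$\|1_{O_t}Q_t\phi\|^2\le\frac2t\sum_{s<t}|\langle\phi1_{O_t},U^s\phi\rangle|.$$
The times $s\le tr^{-3b}$ contribute at most $Cr^{-3b}\|\phi\|^2$. For the other times, Schur's test lets us replace $N_s$ by its mean, with error $r^{-3b}\|\phi\|^2$. By (6.8), the resulting form is at most
$$C\int_{[-\pi,\pi]^d}|\hat\phi(k)|^2\big(|\varphi_s(k)|+p^{0.78}\big)\,dk.$$

Since $\phi$ has mean zero on $2r$-cubes, it is the discrete divergence of a field of norm at most $Cr\|\phi\|$. Since it is constant on $r$-cubes, $\|\phi-\phi(\cdot+y)\|^2\le C|y|r^{-1}\|\phi\|^2$. Hence frequencies outside $r^{-1-2b}\le|k|\le r^{-1+4b}$ carry a fraction at most $Cr^{-4b}$ of $\|\phi\|^2$.

Inside this range, $r^{3b/2}\le|k|L_s\le r^{9b}$, and also $ps\ge r^{6b}$. So $|\varphi_s(k)|\le r^{-3b}$. This follows from (8.2) if $s\ge p^{-1.1}$, and from Lemmas 4.1 and A.1(a) otherwise.

Therefore $\|1_{O_t}Q_t\phi\|^2\le Cr^{-3b}\|\phi\|^2$. This proves (H1), and with it Theorem 3.1. ∎

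### 8.4. Proof of Theorem 1.1

All preceding estimates now hold at all times. By (6.8), $\theta\ge1-p^{0.78}$ and $\theta_t=\theta+O(t^{-1/6})$. We have
$$\mathbb E|X(T)|^2=d\theta_T\sigma_T^2+\mathbb E\big[|X(T)|^2;\,\tau\le L_T\big].$$
By Proposition 5.5 at time $L_T$, the last term is $\prec p^{0.78}L_T/p$. The displayed bound of the theorem now follows from (8.1).

Splitting $jt$ repeatedly into multiples of $t$ and using (8.3) gives $|\sigma_{jt}^2/(jt)-\sigma_t^2/t|\le C_pt^{-c}$ for all $j$. Comparing both $t$ and $t'$ with $tt'$, we see that $\sigma_t^2/t$ converges, at rate $t^{-c}$. Its limit is $\sigma^2$. ∎

## 9. Proof of the local limit theorem

Now $p$ is fixed. Multiplicative constants may depend on it, but exponents do not. Let $t$ be large, $n\asymp t^{1/(200d^2)}$ and $T=t/n$.

### 9.1. The noisy walk

For states $z,z'$ whose parities differ by $s$, put
$$\mathsf G_s(z,z')=(d\theta)^{-1}\mathsf g_s(x'-x)1_O(z)1_O(z').$$
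For other pairs put $\mathsf G_s(z,z')=0$.

**Lemma 9.1.** *Uniformly in $z$, we have $\mathbb E|P^t(z_0,z)-\mathsf G_t(z_0,z)|\le Ct^{-d/2-c}$.*

*Proof.* Let $\beta_s=P^s(\cdot,z)$ for $t/4\le s\le3t/4$. By (6.6) with $r\asymp L_t/\log T$ and $\zeta=\delta$, w.o.p. $\beta_s\prec t^{-d/2}$. By (6.1), the average of $\mathcal D(\beta_s)$ over these $s$ is $\prec t^{-d/2}/n$.

Let $r\asymp t^{1/2-c'}$, with $c'(d)>0$ small. By (6.5), the average over $s$ of $\sum_B\operatorname{osc}_B(\beta_s)$, summed over $r$-cubes, is $\prec t^{-d/2-2c'}$.

By reversal, Lemma 7.2, (7.2) and (8.2), the Fourier transform of $\beta_s$ is within $t^{-c}$ of $1_O(z)$ times the Gaussian one. This holds in $L^2(\mathbb P)$, for $|k|\le t^{c-1/2}$. Smoothing as after Lemma 8.1 gives
$$\Big\|\langle1_B,\beta_s\rangle-1_O(z)\int_B\mathsf g_s(y-x)\,dy\Big\|_{L^2(\mathbb P)}\le Ct^{-c},$$
with $c$ independent of $c'$. Together with Lemma 6.3, this identifies the optimal constants in the cubes $B$ within distance $2t^\epsilon L_t$ of $x$, provided $c'\ll c/d$. Farther out, $\beta_s$ has expected mass at most $Cn\delta$, by (7.1) and Proposition 5.5.

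Hence the average over $s$ of $\mathbb E\|\beta_s-\mathsf G_s(\cdot,z)\|^2$ is at most $Ct^{-d/2-c}$. The same holds for rows, by reversal.

Apply Cauchy–Schwarz to $P^t=P^{t-s}P^s$ and average over $s$. Finally, by Lemma 6.3, w.o.p. $\mathsf G_{t-s}\mathsf G_s(z_0,z)=\mathsf G_t(z_0,z)+O(t^{-d/2-c})$. ∎

### 9.2. The two arms

Let $\mathcal A_m$ be the event that $U^sz_0$, $0\le s\le m$, and $U^{-s}z$, $1\le s\le m$, lie on different edges. Thus $\vartheta(z)=\mathbb P(\mathcal A_\infty)$.

On $\mathcal A_m\setminus\mathcal A_\infty$, either one of the two periods is finite and at least $m$, or the orbit of $z_0$ is infinite and passes through $z$ or $\mathsf rz$ at a time $|s|\ge m$. By (6.7) and reversal,
$$\mathbb P(\mathcal A_m\setminus\mathcal A_\infty)\le Cm^{-1/3}.\tag{9.1}$$
For $m=\lfloor\|x\|_\infty/3\rfloor$ the two arms are independent, so $\vartheta(z)=\theta^2+O(|x|^{-1/3})$. Clearly $\vartheta(z_0)=\theta$.

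For arms of length at most $t$, we also have
$$\mathbb E\big[\#\{\text{common sites}\};\ \text{the arms are edge-disjoint trails}\big]\le Ct^{2/3}.\tag{9.2}$$
Indeed, suppose they first reach a site $y\notin\{0,x\}$ after $s$ and $s'$ steps. Up to these times they do not depend on $\omega_y$. With probability at least $p/(2d)$, the value $\omega_y$ joins them, and then $W(s+s')=z$ and $\tau\ge s+s'$. By (6.7), the expectation is at most $2+C\sum_{u\le2t}u^{1+\epsilon-d/2}$.

### 9.3. Proof of Theorem 1.2

Let $\mathcal E=\{W(t)=z,\ \tau\ge t\}$, computed in $\omega'$. By Lemma 9.1 and (9.1), for both $m=L$ and $m=\infty$,
$$\mathbb E\big[1_{\mathcal A_m}P^t(z_0,z)\big]=\frac{\vartheta(z)}{d\theta}\,\mathsf g_t(x)+O(t^{-d/2-c}).\tag{9.3}$$
Divide $(0,t]$ into three nearly equal windows. Any pair of times misses at least one of them.

*Upper bound.* Fix $\omega'\in\mathcal E$. Besides the event in Lemma 2.1(c), exclude marks on the first and last $L+1$ steps, and pairs of distinct marks within $L$ steps of each other. The total conditional probability excluded is at most $CM/T+Cn\delta$.

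Outside these events, $\mathcal A_L$ holds in $\omega$. Also, time $0$ and every active time are followed by $L$ steps on which $\omega=\omega'$, so the noisy walk is never killed. Hence
$$(1-Cn\delta)\,\mathbb P(\mathcal E)\le\mathbb E\big[1_{\mathcal A_L}P^t(z_0,z)\big]+CT^{-1}\mathbb E[M;\mathcal E].$$

The variable $M$ is at most twice the number of pairs of consecutive visits to a site that are more than $h$ steps apart. For each window, apply Lemma 6.2 with the following $H$. It counts such pairs within each arm and the sites common to both arms, and it vanishes unless the arms are edge-disjoint trails.

By (6.8), stationarity and (9.2), $\mathbb EH\le Ct\delta$. So the last term above is at most $Cn\delta t^{\epsilon-d/2}$.

*Lower bound.* Suppose that $\mathcal A_\infty$ holds in $\omega$, and that the noisy walk reaches $z$ at time $t$ with no defect and no active time at a crowded mark. Then it follows the ray of $\omega'$.

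If this ray had period $\pi<t$, the times $1,\dots,t-\pi$ would be spent at sites visited twice, and so would be inactive. Then $z=U^{t-\pi}z_0$ in $\omega$, contradicting $\mathcal A_\infty$. So $\mathcal E$ holds. It remains to bound the two excluded contributions to (9.3).

Given $\omega$, the path and its active times, the coins at the other sites succeed with probability at most $2\rho$. There are at most $2\rho t$ active times, except with probability $e^{-cn}$. So, in the absence of defects, crowded marks remove a fraction at most $Cn\delta$.

For a defect, bound the transition probability across a window that it misses by $CL^{-d}$, using (6.6). Then reverse the part of the path after that window. This leaves two independent noisy walks, from $z_0$ and $\mathsf rz$, which survive and have a defect.

By (9.1), $\mathcal A_\infty$ holds in $\omega$ but fails in $\omega'$ with probability at most $C\rho L+CL^{-1/3}\le C\delta$. For the two rays of $\omega'$, (6.9) and (9.2) give $\mathbb E[M;\mathcal A_\infty]\le Ct\delta$. By Lemma 2.1(c), defects therefore contribute at most
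$$CL^{-d}n\delta\le Cn^{1+d/2}\delta\,t^{-d/2}\le Ct^{-d/2-c}.$$
This proves Theorem 1.2. ∎

*Proof of Corollary 1.3.* The first formula is the case $z=z_0$. For $z\ne z_0$, the probability of visiting $z$ is $\sum_{t\ge1}\mathbb P(W(t)=z,\ \tau\ge t)$. The times $t\le|x|^{2-5\epsilon}$ are negligible by Proposition 5.5. Over the other times, the errors in Theorem 1.2 add up to $O(|x|^{2-d-c})$. It remains to sum over times of the correct parity, using
$$\int_0^\infty\mathsf g_t(x)\,dt=\frac{\Gamma(\frac d2-1)}{2\pi^{d/2}\sigma^2}\,|x|^{2-d}.\qquad∎$$

## Appendix A. Elementary estimates for the driving walk

**Lemma A.1.** *Let $|k|_*$ be the distance from $k$ to $\{0,(\pi,\dots,\pi)\}$ modulo $2\pi$.*

*(a) We have $|\mathbb Ee^{ik\cdot\tilde X(t)}|\le C\exp(-c\min(pt,|k|_*^2L_t^2))$. Consequently $\mathbb P(\tilde X(t)=x)\le CL_t^{-d}+Ce^{-cpt}$.*

*(b) The walk returns to the origin with probability at most $Cp$.*

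*(c) For $t\ge1/p$, we have $\frac pt\mathbb E|\tilde X(t)|^2=\frac{2d-1}{d-1}+O(p+\frac1{pt})$ and $\mathbb E|\tilde X(t)|^4\le CL_t^4$.*

*Proof.* The walk consists of straight runs with independent geometric lengths of parameter $p'=p\frac{2d-2}{2d-1}$. Each run has a uniform direction perpendicular to the previous one.

(a) Choose perpendicular $v,v'$ such that $k\cdot(v-v')$ is at distance at least $c|k|_*$ from $2\pi\mathbb Z$. Group the runs in consecutive pairs. Except with probability $Ce^{-cpt}$, at least $cpt$ completed pairs have directions $(v,v')$ and total length at least $1/p$.

Given all directions and the total lengths of the pairs, the turning times inside the completed pairs are independent and uniform. Each of the pairs above contributes a factor of modulus at most $1-c\min(1,|k|_*^2/p^2)$. Fourier inversion gives the second claim.

(b) Suppose that axis $i$ is used by $m_i$ of the first $j-1$ runs, where $j\ge2$. If $m_i\ge1$, the $i$-th coordinate takes any given value with probability at most $Cp/\sqrt{m_i}$. At least one axis other than that of run $j$ has been used. So a return during run $j$ has probability at most $Cp\,\mathbb E\prod_i(1+m_i)^{-1/2}\le Cpj^{-d/2}$, which is summable.

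(c) The velocity correlations are $(1-p')^{|s-s'|}$, which gives the variance, as in [EGH]. Up to a bounded term, $p'\tilde X$ is a martingale whose increments have conditional second and fourth moments $O(p)$. This gives the fourth moment. ∎

## Appendix B. Summary of notation

| Notation | Meaning | Section |
|---|---|---|
| $L_t,\ \eta,\ r_0,\ t_*$ | Diffusive length, $1/\log(1/p)$, kinetic scales | 1.4 |
| $w,\ w_2$ | Weight of a site, weight of sites visited twice | 2.1, 4 |
| $P,\ \rho,\ \delta$ | Noisy walk, noise rate, coupling error per $T$ steps | 2.2 |
| $O_T,\ \mathcal V$ | States on long orbits, sites without short returns | 2.2 |
| $\Pi_r,\ Q_s$ | Averages over cubes and along rays | 3 |
| $\mathcal D,\ \operatorname{osc},\ \lambda$ | Dissipation, oscillation, range in time $T$ | 6 |
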